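\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate,mathtools}
\usepackage[T1]{fontenc}
\usepackage[margin=24truemm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Main Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}_3}
\newcommand{\mzv}{\mathcal{H}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\gm}{\mathfrak{g}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\DD}{\mathfrak{D}}
\newcommand{\xy}{\langle x,y\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\arsinh}{arsinh}

\title[A Broadhurst--Kreimer formula modulo $3$]
{A Broadhurst--Kreimer formula modulo $3$ and multiple zeta values of maximal depth}
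\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We determine the depth filtration of motivic multiple zeta values modulo $3$ in all weights and depths, and we show that the depth-graded motivic Lie algebra modulo $3$ is free on explicit generators. A refinement modulo $9$ then bounds the number of irreducible motivic multiple zeta values of weight $3r$ and depth $r$ by $O(1.466^r)$. The Broadhurst--Kreimer conjecture predicts the growth rate $1.380\ldots$ for this number. Both results rest on a freeness theorem for operators which come from the Galois action on the pro-$3$ fundamental group of $\mathbb{P}^1\setminus\{0,1,\infty\}$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we prove an analogue modulo $3$ of the Broadhurst--Kreimer conjecture \cite{BK}, and we bound the dimensions in the original conjecture on the line where the depth is maximal. The conjecture describes how many multiple zeta values of a given weight and depth cannot be reduced to smaller depth.

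The \emph{multiple zeta value} of an index $(k_1,\dots,k_r)$ of positive integers with $k_1\geq2$ is
\begin{align*}
\zeta(k_1,\dots,k_r)\coloneqq\sum_{n_1>\cdots>n_r>0}n_1^{-k_1}\cdots n_r^{-k_r}\,.
\end{align*}
We call $k_1+\cdots+k_r$ its weight and $r$ its depth. Let $\mzv=\bigoplus_k\mzv_k$ be the algebra of motivic multiple zeta values, which maps onto the algebra spanned by these real numbers. By \cite{DG} and \cite{Br1}, its dimensions are given by
\begin{align}\label{eq:dim}
\sum_{k\geq0}\dim_\QQ\mzv_k\,s^k=\frac{1}{1-s^2-s^3}\,.
\end{align}
Write $\DD_r\mzv$ for the span of the values of depth at most $r$. The motivic Broadhurst--Kreimer conjecture (see \cite{Br2}) refines \eqref{eq:dim} to
\begin{align*}
\sum_{k,r\geq0}\dim_\QQ\gr^\DD_r\mzv_k\,s^kt^r
\stackrel{?}{=}\frac{1+\mathbb{E}t}{1-\mathbb{O}t+\mathbb{S}t^2-\mathbb{S}t^4}\,,
\end{align*}
where
\begin{align*}
\mathbb{E}=\frac{s^2}{1-s^2},\qquad
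\mathbb{O}=\frac{s^3}{1-s^2},\qquad
\mathbb{S}=\frac{s^{12}}{(1-s^4)(1-s^6)}\,.
\end{align*}
The series $\mathbb{S}$ counts cusp forms for $\operatorname{SL}_2(\ZZ)$.

We also need the version for Lie algebras. The weight of a word in $x$ and $y$ is its length, and its depth is the number of letters $y$. For $\psi\in\QQ\xy$, let $D_\psi$ be the derivation with $D_\psi(x)=0$ and $D_\psi(y)=[\psi,y]$. The \emph{Ihara action} and the \emph{Ihara bracket} are
\begin{align}\label{eq:ihara}
\rho(\psi)w\coloneqq w\psi+D_\psi(w),\qquad
\{\psi,\phi\}\coloneqq\rho(\psi)\phi-\rho(\phi)\psi\,.
\end{align}
The \emph{motivic Lie algebra} $\gm\subset\QQ\xy$ is dual to the space of motivic multiple zeta values modulo products and $\zeta(2)$. By \cite{Br1}, it is free for the Ihara bracket, with one generator in each odd weight $\geq3$. Let $\DD^r\gm$ be the subspace of elements which contain no word of depth less than $r$. The number of irreducible values of weight $k$ and depth $r$ is $D_{k,r}\coloneqq\dim_\QQ\gr_\DD^r\gm_k$, and the conjecture takes the form
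\begin{align}\label{eq:BK}
\prod_{k,r\geq1}(1-s^kt^r)^{D_{k,r}}\stackrel{?}{=}1-\mathbb{O}t+\mathbb{S}t^2-\mathbb{S}t^4\,.
\end{align}
It is supported by results of Zagier and Goncharov in depths two and three (see \cite{Go,IKZ,Br2}), and by computations in bounded weight, for example those of Naef and Willwacher \cite{NW}. We are interested in statements in which the depth is unbounded.

The integral structure of $\mzv$ has recently been described at the prime $2$. Building on \cite{HMSW}, Hirose \cite{Hi} proved that the values with $k_i\in\{2,3\}$ form a basis over $\ZZ_{(2)}$. We consider the prime $3$. Let $\mzv_\ZZ$ be the $\ZZ$-span of the motivic multiple zeta values, put $\overline{\mzv}\coloneqq\mzv_\ZZ/3\mzv_\ZZ$, and let $\DD_r\overline{\mzv}$ be the span of the classes of the values of depth at most $r$. Similarly, let $\overline{\gm}\subset\FF\xy$ be the reduction of $\gm\cap\ZZ\xy$, with the depth filtration induced from $\FF\xy$. Finally, put
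\begin{align*}
\psi_n\coloneqq\ad(x)^n(y),\qquad \tau\coloneqq[\psi_3,\psi_1]\,,
\end{align*}
where $\ad$ and the square brackets always refer to the usual commutator.

\begin{mainthm}\label{thm:A}
\begin{enumerate}[(i)]
\item We have
\begin{align}\label{eq:mod3}
\sum_{k,r\geq0}\dim_{\FF}\gr^\DD_r\overline{\mzv}_k\,s^kt^r
=\frac{1+(s^2+s^4)t}{1-(s^3+s^5+s^7)t-s^6t^2}\,.
\end{align}
\item The Lie algebra $\gr_\DD\overline{\gm}$ is freely generated by the elements
\begin{align*}
\{\tau,\cdot\}^n(\psi_{2i})\qquad(n\geq0,\ i=1,2,3)\,,
\end{align*}
which have weight $6n+2i+1$ and depth $2n+1$.
\end{enumerate}
\end{mainthm}

For example, the coefficient of $s^6$ in \eqref{eq:mod3} is $2t^2$. So $\zeta(6)$ is divisible by $3$ in $\mzv_\ZZ$, which agrees with the identity $4\zeta(6)=3\zeta(3)^2-3\zeta(4,2)$. Since a rank can only drop modulo a prime, \eqref{eq:mod3} gives a lower bound for $\dim_\QQ\DD_r\mzv_k$ for all $k$ and $r$, and (ii) gives an upper bound for $\dim_\QQ\DD^r\gm_k$. In particular $D_{k,r}=0$ for $k<3r$, as \eqref{eq:BK} requires.

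Our second result concerns the boundary line $k=3r$ in characteristic zero. For $j\geq2$, define integers $L_r(j)$ by
\begin{align*}
\prod_{r\geq1}(1-q^r)^{L_r(j)}=1-q-q^j\,.
\end{align*}
These are the dimensions of the free Lie algebra on two generators of degrees $1$ and $j$. The conjecture \eqref{eq:BK} predicts $D_{3r,r}=L_r(4)$, whose exponential growth rate in $r$ is $1.380\ldots$. The bound $D_{3r,r}\leq\dim\gm_{3r}$ has the rate $2.324\ldots$, and Main Theorem~\ref{thm:A} gives $D_{3r,r}\leq L_r(2)$, with the rate $1.618\ldots$. A congruence modulo $9$ lowers the rate to $1.465\ldots$.

\begin{mainthm}\label{thm:B}
\begin{enumerate}[(i)]
\item There are free generators $\sigma_3,\sigma_5,\sigma_7,\dots$ of $\gm\otimes\QQ_3$ such that the projection onto the free Lie algebra on $\sigma_3$ and $\sigma_9$, which sends the other generators to zero, is injective on $\DD^r\gm_{3r}\otimes\QQ_3$ for every $r\geq1$.
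\item For every $r\geq1$, we have
\begin{align*}
L_r(4)\leq D_{3r,r}\leq L_r(3)\,.
\end{align*}
\end{enumerate}
\end{mainthm}

This falls short of the Broadhurst--Kreimer conjecture on the line $k=3r$, which says that the lower bound is an equality. The gap comes from $\sigma_9$: its coefficient in depth one is divisible by $9$, so our congruence does not see it.

Proving linear independence of motivic periods by reduction modulo a small prime goes back to Deligne \cite{De} and Brown \cite{Br1}, and reduction modulo $2$ is also central in \cite{OAI} and \cite{Hi}. We obtain integral elements from the Galois action studied by Ihara \cite{Ih}, using a symmetric form of a recursion of Sharifi \cite[Section~2]{Sh}. The substitution $x\mapsto x+x^3$ enters our congruences in the same way as the Steenrod operations enter Adams' integrality theorem for the Chern character \cite{Ad}.

Section~\ref{sec:galois} constructs the integral elements. In Section~\ref{sec:leading}, we compute their terms of lowest depth modulo $3$ and state a freeness theorem for these terms. From it we deduce Main Theorem~\ref{thm:A} in Section~\ref{sec:mod3} and Main Theorem~\ref{thm:B} in Section~\ref{sec:mod9}. The freeness theorem is proved in Section~\ref{sec:free}.

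\section{The Galois action on paths}\label{sec:galois}

In this section, we produce $3$-integral elements of $\gm$ and of the dual of $\mzv$ from two elements of the absolute Galois group. The formulas \eqref{eq:ihara} make sense over any commutative ring, and they satisfy
\begin{align*}
\rho(\psi)1=\psi,\qquad[\rho(\psi),\rho(\phi)]=\rho(\{\psi,\phi\})\,.
\end{align*}
An operator has weight $n$ (resp.\ depth $n$) if it raises the weight (resp.\ the depth) by $n$. A bar denotes reduction modulo $3$. We will often use \emph{Lazard elimination} (see \cite[Chapter~0]{Re}): in the free associative algebra on a letter $c$ and a set of letters $S$, the elements $\ad(c)^m(a)$ with $m\geq0$ and $a\in S$ freely generate a subalgebra $E$, and the whole algebra is the free left $E$-module on the powers of $c$.

For a word $w$, let $I(w)\in\mzv$ be its regularized motivic iterated integral from $0$ to $1$, where $x$ and $y$ stand for $dz/z$ and $dz/(z-1)$. By the formulas for shuffle regularization (see \cite{IKZ,Br1}), $I(w)$ is a $\ZZ$-linear combination of motivic multiple zeta values of the same weight and depth as $w$. Let $\VV\subset\QQ\xy$ be the orthogonal complement of $\ker(I)$ for the pairing in which the words are orthonormal, and put
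\begin{align*}
\VV_{\ZZ_3}\coloneqq(\VV\otimes\QQ_3)\cap\ZZ_3\xy,\qquad
\gm_{\ZZ_3}\coloneqq(\gm\otimes\QQ_3)\cap\ZZ_3\xy\,.
\end{align*}
The reduction $\overline{\VV}_k$ of $\VV_{\ZZ_3}$ in weight $k$ is dual to $\overline{\mzv}_k$. The annihilator of $\DD_r\overline{\mzv}_k$ consists of the elements with no word of depth at most $r$, and hence
\begin{align}\label{eq:duality}
\dim\gr^\DD_r\overline{\mzv}_k=\dim\gr_\DD^r\overline{\VV}_k\,.
\end{align}

Let $F$ be the pro-$3$ fundamental group of $\mathbb{P}^1\setminus\{0,1,\infty\}$ at the standard tangential base point at $0$. It is free on the loops $\ell_0$ and $\ell_1$ around $0$ and $1$. We use the coordinates
\begin{align*}
\Lambda\coloneqq\ZZ_3[[F]]=\ZZ_3\langle\!\langle x,y\rangle\!\rangle,\qquad
x=\frac{\ell_0-\ell_0^{-1}}{2},\qquad y=\frac{\ell_1-\ell_1^{-1}}{2}\,.
\end{align*}
The straight path identifies $\Lambda$ with the completed module of paths from $0$ to $1$. An element $g\in\operatorname{Gal}(\overline{\QQ}/\QQ)$ acts on this module by
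\begin{align}\label{eq:action}
g\cdot w(\ell_0,\ell_1)=w\bigl(\ell_0^{\chi(g)},\,f_g\ell_1^{\chi(g)}f_g^{-1}\bigr)f_g\,,
\end{align}
where $\chi$ is the $3$-adic cyclotomic character and $f_g\in[F,F]$ (see \cite{Ih}). Let $G$ be the resulting group of operators on $\Lambda$. Its elements lower neither the weight nor the depth, and $\ker(\chi)\subset G$ is a pro-$3$ group. Complex conjugation $\iota$ acts by $(-1)^k$ in weight $k$. We need the following known facts.

\begin{prop}\label{prop:known}
\begin{enumerate}[(i)]
\item If $v\in\ZZ_3[G]\cdot1$ has no terms of weight less than $k$, then its component of weight $k$ lies in $\VV_{\ZZ_3}$.
\item If $\chi(g)=1$ and $f_g-1$ has no terms of weight less than $k$, then its component $\psi$ of weight $k$ lies in $\gm_{\ZZ_3}$, and $g=1+\rho(\psi)+(\text{higher weight})$.
\item The component of weight $2$ of $f_g$ is $\pm\frac{1}{24}(\chi(g)^2-1)\psi_1$. If $\chi(g)=1$, then its component of weight $3$ and depth $1$ is $\pm\frac{1}{16}\kappa_3(g)\psi_2$, where $\kappa_3$ is the third Soul\'e character.
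\end{enumerate}
\end{prop}

\begin{proof}
The completed space of paths is a pro-object of the category of mixed Tate motives over $\ZZ$ \cite{DG}. The $I(w)$ are the matrix coefficients of the straight path, so $\VV$ is the weight-graded space of the smallest subobject whose Betti realization contains this path. The $3$-adic realization of this subobject is stable under $G$, which gives (i). The Galois action factors through the $\QQ_3$-points of the motivic Galois group, and $\ker(\chi)$ maps to its unipotent radical (see also \cite{HM}). Together with \eqref{eq:action}, this gives (ii). Part (iii) consists of the first two terms of the formula of Anderson, Coleman and Ihara--Kaneko--Yukinari (see \cite[Section~6]{Ih} and \cite[Section~2]{Sh}).
\end{proof}

\begin{lem}\label{lem:elements}
There are $\gamma,g_3\in G$ with
\begin{align*}
\chi(\gamma)=4,\quad\iota\gamma\iota=\gamma,\qquad
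\chi(g_3)=1,\quad\iota g_3\iota=g_3^{-1},\quad\kappa_3(g_3)\in\ZZ_3^\times\,.
\end{align*}
\end{lem}

\begin{proof}
Take $g$ with $\chi(g)=4$. The element $h=g^{-1}\iota g\iota$ lies in $\ker(\chi)$ and satisfies $\iota h\iota=h^{-1}$, so $\gamma=gh^{1/2}$ commutes with $\iota$. Modulo $3$, the character $\kappa_3$ is the Kummer character of $(1-\omega)(1-\omega^2)^4=3(1-\omega^2)^3$, where $\omega$ is a primitive cube root of unity. Since $\sqrt[3]{3}$ lies in no abelian number field, there is $g'\in\ker(\chi)$ with $\kappa_3(g')\in\ZZ_3^\times$. Put $g_3=g'\iota g'^{-1}\iota$. Then $\kappa_3(g_3)=2\kappa_3(g')$.
\end{proof}

The operator $\gamma$ has only components of even weight, and its component of weight $0$ is multiplication by $4^k$ in weight $k$. Let $\Gamma$ be the reduction of its component of weight $2$. We have $\frac12(\ell_0^4-\ell_0^{-4})=4x+10x^3+\cdots$, and $(4^2-1)/24$ is a $3$-adic unit. Therefore
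\begin{align}\label{eq:Gamma}
\Gamma=P+\varepsilon\rho(\psi_1)+Q\,,
\end{align}
where $\varepsilon=\pm1$, and $P$ and $Q$ are the derivations of $\FF\xy$ with
\begin{align*}
P(x)=x^3,\quad P(y)=0,\qquad Q(x)=0,\quad Q(y)=y^3\,.
\end{align*}
The three terms in \eqref{eq:Gamma} have depth $0$, $1$ and $2$.

For odd $m\geq3$, define recursively
\begin{align*}
g_{m+2}\coloneqq g_m^{-4^m/2}\,\gamma g_m\gamma^{-1}\,g_m^{-4^m/2}\,.
\end{align*}
Put $\xi_m\coloneqq\log g_m$, and let $\sigma_m$ be the component of weight $m$ of $f_{g_m}$. We write $T(Z)\coloneqq\gamma Z\gamma^{-1}$ for an operator $Z$. If $Z$ is integral of weight $n$, then $T(Z)$ has the component $4^nZ$ in weight $n$, and its component of weight $n+2$ reduces to $[\Gamma,\overline Z]$.

\begin{prop}\label{prop:recursion}
\begin{enumerate}[(i)]
\item The operator $\xi_m$ has only components of odd weight $\geq m$, and the one of weight $m$ is $\rho(\sigma_m)$, with $\sigma_m\in\gm_{\ZZ_3}$. Moreover,
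\begin{align}
\xi_{m+2}&=(T-4^m)\xi_m+(\text{weight}\geq m+8),\label{eq:xi}\\
\rho(\overline\sigma_{m+2})&=[\Gamma,\rho(\overline\sigma_m)]\,.\label{eq:sigma}
\end{align}
\item Every word in the operators $\Gamma$ and $\rho(\overline\sigma_3)$ sends $1$ to an element of $\overline{\VV}$.
\end{enumerate}
\end{prop}

\begin{proof}
By induction, $\iota g_m\iota=g_m^{-1}$, so $\xi_m$ has only components of odd weight. The first assertion holds for $m=3$ by Proposition~\ref{prop:known}. Assume that it holds for $m$. By the symmetric Baker--Campbell--Hausdorff formula, $\xi_{m+2}-(T-4^m)\xi_m$ is a series of brackets of length at least $3$ in $\xi_m$ and $T\xi_m$. The components of weight $m$ of these two operators are proportional, so the brackets have weight at least $3m+2\geq m+8$. This proves \eqref{eq:xi}, and Proposition~\ref{prop:known}~(ii) gives the first assertion for $m+2$.

The logarithmic series shows that the components of $\xi_m$ of weight $\leq m+4$ are integral, and that the one of weight $m+6$ has denominator at most $3$. Since $4^{m+2}\equiv4^m\bmod3$, the part of weight $m+2$ of \eqref{eq:xi} gives \eqref{eq:sigma}.

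For (ii), let $v=v_k+v_{k+2}+v_{k+4}+\cdots$ be an element of $\ZZ_3[G]\cdot1$, where $v_j$ has weight $j$. Then $(\gamma-4^k)v$ and $\frac12(g_3-g_3^{-1})v$ have the same form, with $k$ replaced by $k+2$ and $k+3$. Their first components reduce to $\Gamma\overline v_k$ and $\rho(\overline\sigma_3)\overline v_k$. Starting from $v=1$, the claim follows from Proposition~\ref{prop:known}~(i).
\end{proof}

\section{Leading terms and the freeness theorem}\label{sec:leading}

In this section, we work over $\FF$, and dots stand for terms of higher depth. Notice that $\psi_3=[x^3,y]$ and $\psi_9=[x^9,y]$.

\begin{lem}\label{lem:leading}
We have
\begin{align*}
\Gamma1=\pm\psi_1,\qquad\Gamma^21=\pm\psi_3+\cdots,\qquad\Gamma^3=\rho(\tau)+\cdots\,.
\end{align*}
For $n\geq0$ and $i=1,2,3$, we have, with a sign depending only on $i$,
\begin{align*}
\overline\sigma_{6n+2i+1}=\pm\{\tau,\cdot\}^n(\psi_{2i})+\cdots\,.
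\end{align*}
\end{lem}

\begin{proof}
The definitions give $[P,\rho(\psi)]=\rho(P\psi)$, $P\psi_n=n\psi_{n+2}$ and $[P,Q]=0$. The first two formulas follow from \eqref{eq:Gamma}. Put $R=\varepsilon\rho(\psi_1)$. In characteristic $3$, the components of $\Gamma^3$ of depth $0$, $1$ and $2$ are
\begin{align*}
P^3,\qquad[P,[P,R]],\qquad[P,[P,Q]]+[R,[R,P]]\,.
\end{align*}
The first is a derivation which kills $x$ and $y$. The second vanishes because $P\psi_3=0$. The third equals $-\rho(\{\psi_1,\psi_3\})$. Since
\begin{align*}
\rho(\psi_1)\psi_3=\psi_1\psi_3+[\psi_4,y],\qquad
\rho(\psi_3)\psi_1=\psi_3\psi_1+[\psi_4,y]\,,
\end{align*}
this is $\rho(\tau)$. We have $\overline\sigma_3=\pm\psi_2+\cdots$ by the choice of $g_3$. The last formula now follows from \eqref{eq:sigma}, $P\psi_2=-\psi_4$, $P\psi_4=\psi_6$ and $\ad(\Gamma)^3=\ad(\Gamma^3)$.
\end{proof}

Let $\ff\subset\FF\xy$ be the Lie algebra generated by $\psi_2,\psi_4,\psi_6$ and $\tau$ under the Ihara bracket, and put
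\begin{align*}
\tau'\coloneqq[\psi_9,\psi_1]\,.
\end{align*}
The following theorem is the algebraic core of the paper. We postpone its proof to Section~\ref{sec:free}.

\begin{thm}\label{thm:free}
\begin{enumerate}[(i)]
\item The elements $wv$, where $w$ is a word in $\rho(\psi_2),\rho(\psi_4),\rho(\psi_6),\rho(\tau)$ and $v\in\{1,\psi_1,\psi_3\}$, are linearly independent over $\FF$.
\item If $u$ is a nonzero noncommutative polynomial in two variables over $\FF$, then
\begin{align*}
u\bigl(\{\psi_2,\cdot\},\{\tau,\cdot\}\bigr)(\tau')\notin\ff\,.
\end{align*}
\end{enumerate}
\end{thm}

\section{Consequences: the depth filtration modulo \texorpdfstring{$3$}{3}}\label{sec:mod3}

In this section, we compare Theorem~\ref{thm:free}~(i) with the known dimensions of $\mzv$ and $\gm$.

\begin{proof}[Proof of Main Theorem~\ref{thm:A}]
Consider the elements $w\,\Gamma^j1$, where $0\leq j\leq2$ and $w$ is a word in $\rho(\overline\sigma_3)$, $\rho(\overline\sigma_5)$, $\rho(\overline\sigma_7)$ and $\Gamma^3$. They lie in $\overline{\VV}$ by Proposition~\ref{prop:recursion}. By Lemma~\ref{lem:leading}, their terms of lowest depth are, up to sign, the linearly independent elements of Theorem~\ref{thm:free}~(i). The right-hand side of \eqref{eq:mod3} counts these terms by weight and depth. At $t=1$ it equals \eqref{eq:dim}, because
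\begin{align*}
(1-s^2-s^3)(1+s^2+s^4)=1-s^3-s^5-s^6-s^7\,.
\end{align*}
So these terms form a basis of $\gr_\DD\overline{\VV}$, and (i) follows from \eqref{eq:duality}.

By Theorem~\ref{thm:free}~(i), the Lie algebra $\ff$ is free on its four generators. By Lazard elimination, the elements $\{\tau,\cdot\}^n(\psi_{2i})$ freely generate a Lie subalgebra of $\ff$. This subalgebra is contained in $\gr_\DD\overline{\gm}$ by Lemma~\ref{lem:leading}. It has one generator in each odd weight $\geq3$, so it has the same dimension as $\gm$ in every weight. This proves (ii).
\end{proof}

By Nakayama's lemma, this proof also shows that $\gm_{\ZZ_3}$ is the free Lie algebra over $\ZZ_3$ on the elements $\sigma_m$.

\section{A congruence modulo \texorpdfstring{$9$}{9} and the maximal depth}\label{sec:mod9}

In this section, we prove Main Theorem~\ref{thm:B}. Modulo $3$, the generators which lie on the line $k=3r$ are the $\sigma_{6n+3}$. Let $a_n$ be the component of depth $2n+1$ of $\overline\sigma_{6n+3}$, so that $a_0=\pm\psi_2$ and $a_{n+1}=\{\tau,a_n\}$. Put $\tau'_l\coloneqq\{\tau,\cdot\}^l(\tau')$ and
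\begin{align}\label{eq:beta}
\beta_n\coloneqq\sum_{i=2}^n(i-1)\binom ni\{a_{n-i},\tau'_{i-2}\}\,.
\end{align}
In particular, $\beta_0=\beta_1=0$.

\begin{prop}\label{prop:mod9}
Modulo $9$, the components of $\sigma_{6n+3}$ of depth less than $2n-1$ vanish, and its component of depth $2n-1$ is $3\beta_n$.
\end{prop}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $m=6n+3$, $\lambda_j=4^{m+j}$ and
\begin{align*}
\varphi(T)=(T-\lambda_0)(T-\lambda_2)(T-\lambda_4)\,.
\end{align*}
By \eqref{eq:xi}, the operator $\rho(\sigma_{m+6})$ is the component of weight $m+6$ of $\varphi(T)\xi_m$. We write
\begin{align*}
\varphi(T)=(T-\lambda_2)(T-\lambda_4)(T-\lambda_6)+(\lambda_6-\lambda_0)(T-\lambda_2)(T-\lambda_4)\,.
\end{align*}
The first summand sends operators of weight $m+2$ or $m+4$ to weight $\geq m+8$, and $\lambda_6-\lambda_0$ is divisible by $9$. So the integral components of $\xi_m$ in these two weights contribute $0$ modulo $9$. The component of weight $m+6$ has denominator at most $3$, and it is multiplied by
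\begin{align}\label{eq:81}
\varphi(\lambda_6)=4^{3m}\cdot4095\cdot4080\cdot3840\equiv81\pmod{243}\,.
\end{align}
Hence
\begin{align}\label{eq:S}
\rho(\sigma_{m+6})\equiv S(\rho(\sigma_m))\pmod9\,,
\end{align}
where, for an integral operator $Z$ of weight $m$, we write $S(Z)$ for the component of weight $m+6$ of $\varphi(T)Z$.

Decompose $S=S_0+S_1+S_2+\cdots$, where $S_j$ raises the depth by $j$. Modulo $3$ we have $S\equiv\ad(\Gamma)^3=\ad(\Gamma^3)$, and Lemma~\ref{lem:leading} gives
\begin{align}\label{eq:Smod3}
S_0\equiv S_1\equiv0,\qquad S_2\equiv\ad(\rho(\tau))\pmod3\,.
\end{align}

Next, we compute $S_0$ modulo $9$. Put $u=\arsinh x$. The part of depth $0$ of $\gamma$ is the algebra automorphism $\gamma_0$ with $\gamma_0(u)=4u$ and $\gamma_0(y)=4y$, and it satisfies $\gamma_0\rho(\psi)\gamma_0^{-1}=\rho(\gamma_0\psi)$. Let $\psi$ be integral of weight $m$, and let $\psi^{[j]}$ be the component of weight $m+j$ of $\psi(\sinh x,y)$. Then $\psi=\sum_j\psi^{[j]}(u,y)$, and $\gamma_0$ multiplies the $j$-th term by $\lambda_j$. Therefore
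\begin{align*}
S_0(\rho(\psi))=\varphi(\lambda_6)\rho(\psi^{[6]})\,.
\end{align*}
The element $27\psi^{[6]}$ is the component of weight $m+6$ of
\begin{align*}
\psi\Bigl(x+\tfrac12x^3+\tfrac{3}{40}x^5+\tfrac{3}{560}x^7,\,y\Bigr)\,.
\end{align*}
Let $P_3$ be the component of weight $6$ of the substitution $x\mapsto x+x^3$. Then $27\psi^{[6]}\equiv-P_3\psi\bmod3$, and \eqref{eq:81} gives
\begin{align}\label{eq:S0}
S_0(\rho(\psi))\equiv-3\rho(P_3\psi)\pmod9\,.
\end{align}

The components of $\sigma_m$ of depth $\leq2n$ are divisible by $3$ by Lemma~\ref{lem:leading}, and those of depth $\leq2n-2$ are divisible by $9$ by induction. By \eqref{eq:S}--\eqref{eq:S0}, the components of $\sigma_{m+6}$ of depth $\leq2n$ vanish modulo $9$, and the one of depth $2n+1$ is
\begin{align*}
3\bigl(\{\tau,\beta_n\}-P_3a_n\bigr)\pmod9\,.
\end{align*}
The substitution $x\mapsto x+x^3$ preserves the Ihara bracket. Over $\FF$, it sends $\psi_2$ to $\psi_2+2\psi_4+\psi_6$ and $\tau$ to $\tau+\tau'+[\psi_9,\psi_3]$. So $P_3a_n$ is the sum of the terms obtained from $\{\tau,\cdot\}^n(a_0)$ by replacing one $\tau$ with $\tau'$, and the Leibniz rule gives
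\begin{align*}
P_3a_n=-\sum_{i=1}^n\binom ni\{a_{n-i},\tau'_{i-1}\}\,.
\end{align*}
The coefficient of $\{a_{n+1-i},\tau'_{i-2}\}$ in $\{\tau,\beta_n\}-P_3a_n$ is therefore
\begin{align*}
(i-1)\binom ni+(i-2)\binom{n}{i-1}+\binom{n}{i-1}=(i-1)\binom{n+1}{i}\,,
\end{align*}
which is its coefficient in $\beta_{n+1}$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{thm:B}]
Let $v\in\gm_{\ZZ_3}$ be of weight $3r$, with no word of depth less than $r$. The generators in Main Theorem~\ref{thm:A}~(ii) with $i=2,3$ have depth less than one third of their weight, and for $i=1$ equality holds. Hence
\begin{align*}
v=H(\sigma_3,\sigma_9,\sigma_{15},\dots)+3v'
\end{align*}
for a Lie polynomial $H$ over $\ZZ_3$ and some $v'\in\gm_{\ZZ_3}$, both of weight $3r$. We claim that $\overline H$ involves only its first two variables. Applied to an element $v$ which is not divisible by $3$, this gives (i).

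Regard $\overline H$ as an element of the free associative algebra on the $a_n$, and write $\overline H=\sum_nu_na_n$. We let this algebra act on $\FF\xy$ by $a_n\cdot\phi=\{a_n,\phi\}$. Now expand $H(\sigma_3,\sigma_9,\dots)$ modulo $9$ into components of fixed depth. In a nonzero term, at most one factor $\sigma_{6n+3}$ contributes a component of depth less than $2n+1$. By Proposition~\ref{prop:mod9}, there is no term of depth less than $r-2$, and the component of depth $r-2$ is obtained by replacing one $a_n$ in $\overline H$ with $3\beta_n$ in all possible ways. By induction on the length of a Lie monomial, this component is $3\sum_nu_n\cdot\beta_n$.

Since $v$ has no word of depth $\leq r-2$, it follows that $\overline{v'}\in\DD^{r-2}\overline{\gm}$, and that its component of depth $r-2$ is $-\sum_nu_n\cdot\beta_n$. So this sum lies in $\gr_\DD\overline{\gm}\subset\ff$. By \eqref{eq:beta} and Theorem~\ref{thm:free}~(ii), we get
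\begin{align*}
\sum_{n\geq2}\sum_{i=2}^n(i-1)\binom ni u_na_{n-i}\tau^{i-2}=0
\end{align*}
in the free associative algebra on two symbols $a_0$ and $\tau$, in which $a_n=\ad(\tau)^n(a_0)$. By Lazard elimination, $(i-1)\binom niu_n=0$ for all $2\leq i\leq n$. We take $i=2$ if $n=2$, and $i=3\lfloor n/3\rfloor$ if $n\geq3$. By Lucas' theorem the coefficient is then nonzero modulo $3$, so $u_n=0$ for all $n\geq2$.

A Lie polynomial which involves a letter contains a word ending in this letter. Indeed, order the alphabet so that this letter is the smallest. The smallest word of a multihomogeneous component involving it is a Lyndon word \cite[Chapter~5]{Re}, so it starts with this letter, and its reversal also occurs. This proves the claim.

By Main Theorem~\ref{thm:A}~(ii) we have $\DD^{r+1}\gm_{3r}=0$, and hence $D_{3r,r}=\dim\DD^r\gm_{3r}$. The upper bound in (ii) therefore follows from (i). For the lower bound, Ihara's relation in weight $12$ gives a nonzero linear combination $e$ of $\{\sigma_3,\sigma_9\}$ and $\{\sigma_5,\sigma_7\}$ without terms of depth $\leq2$. Since $D_{k,r}=0$ for $k\not\equiv r\bmod2$, it has no terms of depth $3$ either (see \cite{Br2} for both facts). The elements $\sigma_3$ and $e$ of the free Lie algebra $\gm\otimes\QQ_3$ are linearly independent, so they freely generate a Lie subalgebra. Its part of weight $3r$ has dimension $L_r(4)$ and lies in $\DD^r\gm_{3r}\otimes\QQ_3$.
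\end{proof}

\section{Proof of the freeness theorem}\label{sec:free}

In this section, we prove Theorem~\ref{thm:free}. The argument takes place over $\FF$ and is independent of Sections~\ref{sec:mod3} and~\ref{sec:mod9}. We write $L(g)$ and $R(g)$ for left and right multiplication by $g$.

\subsection{A quotient of the Ihara action}

Let $W=\FF\langle e_0,e_1,e_2,\dots\rangle$, and define a surjective linear map by
\begin{align*}
\pi:\FF\xy\longrightarrow W,\qquad
x^{n_0}yx^{n_1}\cdots yx^{n_r}\longmapsto(-1)^{n_0}e_{n_1}\cdots e_{n_r}\,.
\end{align*}
The operator $\rho(\psi)$ sends this word to the sum of the terms obtained by replacing $x^{n_0}$ with $x^{n_0}\psi$, or one of the other $x^{n_i}$ with $[x^{n_i},\psi]$. It therefore induces on $W$ the operator
\begin{align*}
\rho_W(\psi)=L(\pi\psi)+d_\psi\,.
\end{align*}
Here $d_\psi$ is the derivation for which $d_\psi(e_n)$ is obtained from $[x^n,\psi]$ by rewriting each word $x^{m_0}y\cdots yx^{m_j}$ as $e_{m_0}\cdots e_{m_j}$. In particular, $d_\psi(e_0)=0$. For even $j$ we have $d_{\psi_j}(e_n)=\sum_i(-1)^i\binom ji[e_{n+i},e_{j-i}]$, and expanding $\tau$ and $\tau'$ gives
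\begin{align}
d_{\psi_2}(e_n)&=[e_n,e_2]+[e_{n+1},e_1]+[e_{n+2},e_0],\label{eq:d2}\\
d_\tau(e_n)&=[e_n,[e_3,e_1]]+[e_{n+1},[e_0,e_3]]+[e_{n+3},[e_1,e_0]]\,,\label{eq:dtau}
\end{align}
and the formula \eqref{eq:dtau} with $3$ replaced by $9$ for $d_{\tau'}$. Further,
\begin{align*}
\pi\tau=[e_0+e_3,e_0+e_1],\qquad\pi\tau'=[e_0+e_9,e_0+e_1]\,.
\end{align*}

We give $e_n$ the \emph{order} $\mu(e_n)=\lfloor n/3\rfloor$ and extend $\mu$ additively to words. The derivations $d_{\psi_2}$, $d_{\psi_4}$, $d_{\psi_6}$, $d_\tau$ and $d_{\tau'}$ raise the order by at least $0$, $1$, $2$, $1$ and $3$. We write $O(j)$ for an operator which raises the order by at least $j$. Put $\theta\coloneqq[e_3,e_1]$ and
\begin{gather*}
A\coloneqq\rho_W(\psi_6),\qquad B\coloneqq\rho_W(\psi_4-\psi_6),\qquad C\coloneqq\rho_W(\psi_2+\psi_4+\psi_6),\\
\Theta\coloneqq\rho_W(\tau)-[A,B],\qquad\Theta'\coloneqq\rho_W(\tau')-[A,B]\,.
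\end{gather*}

\begin{lem}\label{lem:operators}
We have
\begin{gather*}
A=L(e_0)+O(1),\qquad B=L(e_1)+O(1),\qquad C=L(e_2)+d_{\psi_2}+O(1),\\
\Theta=L(-\theta-[e_0,e_4])+d_\tau+O(2),\qquad
\Theta'=L(\theta+[e_0,e_3]-[e_0,e_4])+O(2)\,.
\end{gather*}
\end{lem}

\begin{proof}
Since $\pi\psi_j=(-1)^j\sum_i\binom jie_i$, we get
\begin{align}\label{eq:values}
A1=e_0-e_3+e_6,\qquad B1=e_1-e_3+e_4-e_6,\qquad C1=e_2+e_4+e_6\,.
\end{align}
This gives the first line. Using $d_{\psi_4}(e_0)=0$, we also obtain
\begin{align*}
[A,B]=L\bigl([e_0,e_1]-[e_0,e_3]+[e_0,e_4]-\theta\bigr)+O(2)\,,
\end{align*}
and the second line follows from the formulas for $\pi\tau$ and $\pi\tau'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:free}~(i)}

By \eqref{eq:values}, we have
\begin{align*}
v_1\coloneqq A1+\pi\psi_3=e_3+e_6,\qquad
v_2\coloneqq B1+\pi\psi_1-\pi\psi_3=e_4-e_6\,.
\end{align*}
Passing from the four operators of the theorem to $A,B,C,\Theta$ is an invertible change of generators of a free algebra. Passing from $1,\pi\psi_1,\pi\psi_3$ to $1,v_1,v_2$ is an invertible change of generators of a free module over it. So it suffices to show that the words in $A,B,C,\Theta$, applied to $1,v_1,v_2$, are linearly independent.

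We define a second grading by
\begin{align*}
\nu(e_0)=1,\qquad\nu(e_1)=\nu(e_2)=0,\qquad\nu(e_n)=n-3\quad(n\geq3)\,,
\end{align*}
and order the bidegrees $(\mu,\nu)$ lexicographically. By Lemma~\ref{lem:operators}, \eqref{eq:d2} and \eqref{eq:dtau}, the components of smallest bidegree of $A,B,C,\Theta$ are
\begin{align*}
\mathsf A=L(e_0),\qquad\mathsf B=L(e_1),\qquad\mathsf C=L(e_2)+d,\qquad\mathsf T=-L(\theta)+d'\,,
\end{align*}
where $d$ and $d'$ are the derivations with
\begin{align*}
d(e_n)=\begin{cases}0,&n\leq2,\\ [e_n,e_2],&n\geq3,\end{cases}
\qquad
d'(e_n)=\begin{cases}0,&n=0,\\ [e_n,\theta],&n\geq1.\end{cases}
\end{align*}
Those of $1,v_1,v_2$ are $1,e_3,e_4$. The component of smallest bidegree of a nontrivial relation would give a nontrivial relation among the words in $\mathsf A,\mathsf B,\mathsf C,\mathsf T$ applied to $1,e_3,e_4$. We show that there is no such relation, and we begin with the words without $\mathsf A$.

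\begin{lem}\label{lem:three}
The words in $\mathsf B,\mathsf C,\mathsf T$, applied to $1,e_3,e_4$, are linearly independent.
\end{lem}

\begin{proof}
These operators preserve $W_+=\FF\langle e_1,e_2,e_3,e_4\rangle$. On $W_+$ we have
\begin{align*}
\mathsf T=L(\theta)+R(\theta),\qquad\mathsf C=R(e_2)+\nabla\,,
\end{align*}
where the derivation $\nabla=\ad(e_2)+d$ sends $e_1$ to $[e_2,e_1]$ and kills $e_2,e_3,e_4$. Let $b_m$, $h_m$ and $k_m$ be the images of $e_1$, $e_3$ and $e_4$ under $\ad(e_2)^m$. They freely generate a subalgebra $E$, and $W_+=\bigoplus_nEe_2^n$. Since $[\mathsf C,L(g)]=L(\nabla g)$ and $[\mathsf C,R(g)]=R(dg)$, we have
\begin{align*}
\mathsf B_m&\coloneqq\ad(\mathsf C)^m(\mathsf B)=L(b_m),\\
\mathsf T_m&\coloneqq\ad(\mathsf C)^m(\mathsf T)=L([h_0,b_m])+(-1)^mR([h_m,b_0])\,.
\end{align*}
By Lazard elimination, we have to prove the independence of the elements $w\mathsf C^nv$, where $w$ is a word in the $\mathsf B_m$ and $\mathsf T_m$, $n\geq0$ and $v\in\{1,h_0,k_0\}$. We have $\mathsf C^nv=ve_2^n$, and hence
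\begin{align*}
w\mathsf C^nv\in(wv)e_2^n+\bigoplus_{j<n}Ee_2^j\,.
\end{align*}
So it is enough to treat the elements $wv\in E$.

We set $h_m=0$ for $m\geq1$ and put $c_m=[h_0,b_m]$. The operators become
\begin{align*}
\mathsf B_m=L(b_m),\qquad\mathsf T_0=L(c_0)+R(c_0),\qquad\mathsf T_m=L(c_m)\quad(m\geq1)\,.
\end{align*}
By eliminating $h_0$, we write this quotient of $E$ as $\bigoplus_jE'h_0^j$, where $E'$ is free on a set of letters which contains all $b_m$, all $c_m$ and $k_0$. Since $wh_0\in(w1)h_0+E'$, it remains to prove the independence of the elements $w1$ and $wk_0$ of $E'$.

Let $\widetilde w$ be the word obtained from $w$ by $\mathsf B_m\mapsto b_m$ and $\mathsf T_m\mapsto c_m$. The only word in $wk_0$ which ends in $k_0$ is $\widetilde wk_0$, and $k_0$ does not occur in any $w1$. So the $wk_0$ cannot occur in a relation. If $w$ ends in exactly $n$ letters $\mathsf T_0$, then $w1$ is the sum of $2^n\widetilde w$ and a combination of words which end in more than $n$ letters $c_0$. So the $w1$ are independent as well.
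\end{proof}

Each $\mathsf G\in\{\mathsf B,\mathsf C,\mathsf T\}$ is the sum of a left multiplication and a derivation $\partial$ with $\partial(e_0)=0$, so that
\begin{align}\label{eq:blocks}
\mathsf G(pe_0q)=(\mathsf Gp)e_0q+pe_0\partial(q)\,.
\end{align}
Moreover, $\mathsf G$ raises the length of words by a fixed positive amount. To a word $p_0e_0p_1\cdots e_0p_j$ with $p_i\in W_+$ we attach the sequence of the lengths of $p_0,\dots,p_j$. Let $w_0,\dots,w_j$ be words in $\mathsf B,\mathsf C,\mathsf T$, and let $v\in\{1,e_3,e_4\}$. By \eqref{eq:blocks} and induction on $j$, we have
\begin{align*}
w_0\mathsf Aw_1\cdots\mathsf Aw_jv=(w_01)e_0(w_11)\cdots e_0(w_jv)+(\text{other terms})\,,
\end{align*}
where the other terms also contain $j$ letters $e_0$ and have lexicographically smaller sequences of lengths. The first terms on the right are linearly independent by Lemma~\ref{lem:three}. This proves Theorem~\ref{thm:free}~(i).\qed

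\subsection{Proof of Theorem~\ref{thm:free}~(ii)}

Let $U=\FF\langle e_0,e_1,e_2\rangle$. Modulo terms of order $\geq2$ and terms containing $e_4$ or $e_5$, every Lie element of $W$ of order $\geq1$ equals $\ad(p)(e_3)$ for a unique $p\in U$. We call $p$ its \emph{symbol}.

Consider operators $Z=L(g)+\partial$ of type $O(1)$, where $g$ is a Lie element and $\partial$ is a derivation which preserves Lie elements and kills $e_0$. The symbol of $Z$ is the triple $(p,p_1,p_2)$ of the symbols of $g$, $\partial(e_1)$ and $\partial(e_2)$. We have
\begin{align*}
[L(g')+\partial',L(g)+\partial]=L([g',g]+\partial'g-\partial g')+[\partial',\partial]\,.
\end{align*}
By Lemma~\ref{lem:operators} and \eqref{eq:d2}, the symbols of $[A,Z]$, $[B,Z]$ and $[C,Z]$ are therefore
\begin{align*}
(e_0p,0,0),\qquad(e_1p-p_1,0,0),\qquad([e_2,p]-p_2,\,-p_1e_2,\,-p_2e_2)\,.
\end{align*}
By Lemma~\ref{lem:operators} and \eqref{eq:dtau}, the symbols of $\Theta$ and $\Theta'$ are
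\begin{align*}
(e_1,\ e_2e_0-e_1^2,\ -e_2e_1)\qquad\text{and}\qquad(e_0-e_1,0,0)\,.
\end{align*}

Let $J\subset U$ be the ideal generated by $e_0$ and $e_1$. For $p\in J$ and $q\in\FF[e_2]$, we write $\langle p,q\rangle$ for the triple $(p,(e_2e_0-e_1^2)q,-e_2e_1q)$. These triples form a module $M$ over the free algebra on $A,B,C$, with
\begin{align}\label{eq:module}
\begin{split}
A\langle p,q\rangle&=\langle e_0p,\,0\rangle,\\
B\langle p,q\rangle&=\langle e_1p+(e_1^2-e_2e_0)q,\,0\rangle,\\
C\langle p,q\rangle&=\langle[e_2,p]+e_2e_1q,\,-e_2q\rangle\,.
\end{split}
\end{align}
It is graded by the length of $p$, where $\langle0,e_2^n\rangle$ has degree $n+1$.

\begin{lem}\label{lem:module}
The symbols $\langle e_1,1\rangle$ and $\langle e_0-e_1,0\rangle$ of $\Theta$ and $\Theta'$ freely generate a submodule $M'\subset M$.
\end{lem}

\begin{proof}
For $p\in J$, write its image in the commutative ring $\FF[e_0,e_1,e_2]/(e_0,e_1)^2$ as $\alpha_0(p)e_0+\alpha_1(p)e_1$, with $\alpha_i(p)\in\FF[e_2]$. By \eqref{eq:module}, every homogeneous $\langle p,q\rangle\in M'$ of degree $\geq2$ satisfies $\alpha_1(p)=-q$. In degree $1$, the first entries of the two generators are linearly independent. So an element of $M'$ is determined by its first entry.

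Suppose that $AZ_1+BZ_2+CZ_3=0$ with $Z_i=\langle p_i,q_i\rangle\in M'$. The second entry gives $q_3=0$. Applying $\alpha_0$ to the first entry gives $q_2=0$. We are left with
\begin{align*}
e_0p_1+e_1p_2+e_2p_3-p_3e_2=0\,.
\end{align*}
If $p_3\neq0$, choose a word in $p_3$ which starts with the largest number of letters $e_2$. Every word of $p_3$ contains $e_0$ or $e_1$, so the corresponding word of $e_2p_3$ cannot cancel. Hence $p_3=0$, and then $p_1=p_2=0$. This shows $Z_1=Z_2=Z_3=0$, and the lemma follows by induction on the degree.
\end{proof}

Now assume that $u(\{\psi_2,\cdot\},\{\tau,\cdot\})(\tau')\in\ff$. We have
\begin{align*}
\rho_W(\psi_2)=A-B+C,\qquad\rho_W(\tau)=[A,B]+\Theta,\qquad\rho_W(\tau')=[A,B]+\Theta'\,.
\end{align*}
Applying $\rho_W$, we find a Lie polynomial $K$ with
\begin{align}\label{eq:relation}
u\bigl(\ad(A-B+C),\ad([A,B]+\Theta)\bigr)(\Theta')=K(A,B,C,\Theta)\,.
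\end{align}
The part of order $0$ of $d_{\psi_2}$ kills $e_0,e_1,e_2$. So evaluating \eqref{eq:relation} at $1$ and taking the part of order $0$ gives $K(e_0,e_1,e_2,0)=0$, that is, every term of $K$ involves $\Theta$. Terms which involve two of the operators $\Theta,\Theta'$, counted with multiplicity, have symbol zero. Taking symbols in \eqref{eq:relation} and using Lemma~\ref{lem:module}, we obtain
\begin{align*}
u(A-B+C,[A,B])=0
\end{align*}
in the free algebra on $A,B,C$. The elements $A-B+C$ and $[A,B]$ generate a free subalgebra, so $u=0$. This proves Theorem~\ref{thm:free}~(ii).\qed

\end{document}
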